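# The Shimura lift for covering groups of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tilde G$ be a Brylinski–Deligne cover, of any degree, of a split reductive group with simply connected derived group over a totally imaginary number field. We prove that the Satake parameters of every genuine automorphic representation of $\tilde G$ come from a cuspidal representation of a split linear group, whose dual is a subgroup of maximal rank in the dual group of $\tilde G$. There is no local hypothesis and no assumption of genericity. In particular, genuine automorphic representations of all covers of $\mathrm{Sp}(2r)$ lift to general linear groups. The proof compares only regular elliptic terms of trace formulas, and uses no weighted orbital integrals.

**MSC (2020)** Primary 11F70; Secondary 11F72, 22E50

**Keywords** covering group, Shimura correspondence, trace formula, endoscopy

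## 1. Introduction

### Overview

Let $F$ be a number field containing the group $\mu_n$ of all $n$-th roots of unity, with adèle ring $\mathbb A$. Let $G$ be a split connected reductive $F$-group. By Brylinski–Deligne [BD01], a central extension of $G$ by $K_2$ gives a covering
$$1\to\mu_n\to\tilde G\to G(\mathbb A)\to1$$
that splits over $G(F)$. We fix $\mu_n\subset\mathbb C^\times$ and study genuine representations. Throughout, $F$ is totally imaginary, which is automatic for $n\ge3$. We also assume that $G_{\rm der}$ is simply connected; see Remark 1.1.

Let $T$ be a split maximal torus, with cocharacter lattice $Y$, root system $\Phi$ and Weyl group $W$. The extension determines a $W$-invariant quadratic form $Q:Y\to\mathbb Z$. Its bilinear form satisfies $B(\alpha^\vee,\cdot)=Q(\alpha^\vee)\alpha$. Put
$$Y^!=\{y\in Y:B(y,Y)\subset n\mathbb Z\},\qquad n_\alpha=n/\gcd(n,Q(\alpha^\vee)).$$
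Let $G^!$ be the split group with cocharacter lattice $Y^!$, coroots $n_\alpha\alpha^\vee$ and roots $\alpha^!=\alpha/n_\alpha$. The inclusion $Y^!\subset Y$ gives an isogeny $\iota:T^!\to T$. The dual group $\tilde G^\vee$ of the cover is the Langlands dual of $G^!$ [Mc12, We18]. With the normalization of §2.2, a genuine automorphic representation $\pi$ has a Satake parameter $c(\pi_v)$ in $\tilde G^\vee$ for almost all $v$.

Since Shimura's work on half-integral weight [Sh73], one expects these parameters to be those of an automorphic representation of a linear group; see [GGW18] for the history. This was proved for covers of $\mathrm{GL}(2)$ by Flicker [Fl80]. For $\mathrm{GL}(r)$ there are the theorems of Flicker–Kazhdan [FK86], under local hypotheses, and of Mezo [Me02], under restrictions on $n$. For the double cover of $\mathrm{Sp}(2r)$, Gan–Ichino [GI18] obtained the lift by theta correspondence, and Li [Li24] obtained the multiplicity formula after stabilizing the whole trace formula. Kaplan [Ka19, Ka20] developed the doubling method with a view to higher covers of $\mathrm{Sp}(2r)$, and obtained the lift for $n=2$.

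In this article we prove that the lift exists for all $G$ and all $n$.

### Main results

Call a split reductive $F$-group $H$ *subordinate* to $\tilde G$ if its dual is a connected reductive subgroup of $\tilde G^\vee$ containing the standard maximal torus. Then $T^!$ is a maximal torus of $H$. Examples are $G^!$, its Levi subgroups and its split endoscopic groups.

**Theorem 1.1** (= Theorem 7.1.1). *For every genuine automorphic representation $\pi$ of $\tilde G$, there are a subordinate group $H$ and a cuspidal automorphic representation $\tau$ of $H(\mathbb A)$ such that $c(\tau_v)$ maps to $c(\pi_v)$ for almost all $v$. The infinitesimal characters of $\tau$ and $\pi$ correspond under $d\iota$.*

Thus every partial Langlands $L$-function of $\pi$ is a partial $L$-function of a cusp form on a linear group.

**Theorem 1.2** (= Corollary 7.2.1). *If $\tilde G^\vee$ is $\mathrm{GL}(N,\mathbb C)$, $\mathrm{Sp}(N,\mathbb C)$ or $\mathrm{SO}(N,\mathbb C)$, every genuine automorphic representation has a weak lift to $\mathrm{GL}(N,\mathbb A)$. This applies to the $n$-fold Matsumoto cover of $\mathrm{Sp}(2r)$, with $N=2r+1$ for odd $n$ and $N=2r$ for even $n$.*

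**Remark 1.1.** A cover of an arbitrary split reductive group, together with its automorphic representations, can be pulled back to a $z$-extension. Theorem 1.1 then applies to the pull-back.

**Remark 1.2.** The deep inputs for Theorem 1.1 are the transfer theorem and the fundamental lemma for linear groups and Lie algebras, due to Waldspurger and Ngô. We use neither Arthur's classification nor any weighted fundamental lemma.

### Idea of the proofs

1. We express the regular elliptic terms for $\tilde G$ through those for subordinate groups. Stable conjugacy is defined by the étale description of covers, due to Deligne [De96] and Zhao [Zh22], and is normalized along the Steinberg section. The local identities reduce to standard and non-standard endoscopy for Lie algebras. This reduction follows Li's treatment of the double cover of $\mathrm{Sp}(2r)$ in [Li11]. Related local work on higher covers includes [Li20] and [LZ26].

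2. At one place we insert the $j$-th power of an elementary function in the sense of Labesse [La90]. For large $j$, the product formula leaves only regular elliptic elements in the kernel. This device is due to Flicker–Kazhdan [FK88], who combined it with a supercuspidal component.

3. To dispense with that component, we also insert the $j$-th power of an Archimedean multiplier of small support. This preserves step 2 and damps all but finitely many cuspidal data at any prescribed exponential rate. The remaining data are removed by one fixed operator, constructed as in Lindenstrauss–Venkatesh [LV07] and Beuzart-Plessis–Liu–Zhang–Zhu [BLZZ21]. A cusp form without a lift would then dominate the identity of step 1 as $j\to\infty$.

### Prospects

We do not obtain a multiplicity formula or describe the image of the lift, and we do not treat double covers over fields with a real place. Passing from $H$ to $G^!$ in Theorem 1.1 is a case of endoscopic functoriality between linear groups, which we do not prove in general.

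### Organization

In §2 we normalize Satake parameters, and in §3 we define stable conjugacy. The local identities are proved in §4 and the identity of elliptic terms in §5. The analytic argument is in §6. The main theorems follow in §7.

### Conventions

The letter $k$ denotes a completion of $F$. If $k$ is $p$-adic, it has ring of integers $\mathfrak o$, uniformizer $\varpi$ and residual cardinality $q$. A place is *good* if it lies outside a sufficiently large finite set depending only on the cover and on the choices in §2. At a good place, $K=G(\mathfrak o)$ is viewed as a subgroup of the cover. Absolute Galois groups are denoted by $\Gamma$.

Covers are pushed out to $\mathbb C^\times$ when convenient. Test functions on them are anti-genuine. Archimedean test functions are finite under a maximal compact subgroup. Cuspidal representations need not be unitary. An automorphic representation is an irreducible subquotient of a representation induced from a cuspidal one. Induction and Jacquet modules are normalized.

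We write $f_G(\gamma)$ for the orbital integral multiplied by the square root of the absolute value of the Weyl discriminant. For linear groups and Lie algebras, $f^{\rm st}$ is its sum over a stable class. Hyperspecial subgroups have volume $1$. Measures on isogenous tori correspond through their Lie algebras.

## 2. Covers and their Satake parameters

### 2.1 A lift of the Steinberg section

We recall some facts from [BD01, GG18]. Unipotent subgroups lift canonically to the cover, compatibly with conjugation. Fix a Chevalley system $(x_\alpha)$, and put
$$w_\alpha(c)=x_\alpha(c)x_{-\alpha}(-c^{-1})x_\alpha(c),\qquad h_\alpha(c)=w_\alpha(c)w_\alpha(1)^{-1}$$
in $\tilde G(k)$. With $(\cdot,\cdot)$ the $n$-th Hilbert symbol,
$$h_\alpha(c)h_\alpha(c')=(c,c')^{Q(\alpha^\vee)}h_\alpha(cc'),\qquad [y(c),y'(c')]=(c,c')^{B(y,y')}.\tag{2.1}$$
Along any $y\in Y$, the $K_2$-extension has a section $h_y$ over $F$ satisfying the first relation with $Q(y)$. All these lifts are compatible with the splitting over $G(F)$, and with the splitting over $K$ at good places.

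Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $s_1,\dots,s_r$ the simple reflections. Put $\dot s_i=w_{\alpha_i}(1)$ and $\dot s=\dot s_1\cdots\dot s_r$. The elements $\beta_i=s_1\cdots s_{i-1}\alpha_i^\vee$ form a basis of the coroot lattice. Complete it to a basis $\beta_1,\dots,\beta_d$ of $Y$, and let $T_0$ be the subtorus generated by the $\beta_i$ with $i>r$.

Set $P_i=\mathrm{Ad}(\dot s_1\cdots\dot s_{i-1})\circ h_{\alpha_i}$ for $i\le r$ and $P_i=h_{\beta_i}$ for $i>r$. Define two sections over $T(k)$ by
$$P\Big(\prod\beta_i(c_i)\Big)=P_1(c_1)\cdots P_d(c_d),\qquad \varrho(t)=P(t^{-1})^{-1}.$$

Let $\mathfrak c=T/\!/W$. The elements $t_0\prod_i x_{\alpha_i}(z_i)\dot s_i$, with $t_0\in T_0$, form a section $a\mapsto\gamma(a)$ of $G\to\mathfrak c$ over $\mathbb Z$, whose values are regular in every characteristic. This is Steinberg's theorem [St65], applied in each geometric fiber over $T_0$. We lift the section by
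$$\tilde\gamma(a)=\varrho(t_0)\prod_i x_{\alpha_i}(z_i)\dot s_i.$$
This lift is continuous. It is the rational lift for $a\in\mathfrak c(F)$, and it lies in $K$ for $a\in\mathfrak c(\mathfrak o)$ at a good place.

**Lemma 2.1.1.** *If $t\in T(k)$ is regular with image $a$, then $\varrho(t)$ is conjugate to $\tilde\gamma(a)$.*

*Proof.* Write $t^{-1}=\prod\beta_i(c_i)$, and let $t_0$ be the $T_0$-component of $t$. Let $N$ be the lifted group of points of the positive maximal unipotent subgroup. Since $s_1\cdots s_r$ is reduced,
$$u:=\prod_{i\le r}x_{-\alpha_i}(-c_i^{-1})\in N\prod_{i\le r}w_{\alpha_i}(c_i)\,N=N\,P_1(c_1)\cdots P_r(c_r)\,\dot s\,N.$$
Hence $\varrho(t)u\in N\varrho(t_0)\dot sN$. Every element of this double coset is $N$-conjugate to a value of $\tilde\gamma$, by [St65, 8.9] and [HL12]. Since $t$ is regular, $\varrho(t)u$ is also conjugate to $\varrho(t)$ under the opposite unipotent group. ∎

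### 2.2 Distinguished splittings

Following Gan–Gao [GG18], a *distinguished splitting* is a family of continuous homomorphisms $\sigma_v:T^!(F_v)\to\tilde T(F_v)$ lifting $\iota$, such that:

- $\sigma_v((n_\alpha\alpha^\vee)(c))=h_\alpha(c^{n_\alpha})$ for simple $\alpha$;
- $\sigma_v(T^!(\mathfrak o_v))\subset K_v$ for almost all $v$;
- $\prod_v\sigma_v$ maps $T^!(F)$ into $G(F)$.

For a split group $H$ there is a homomorphism
$$\mathrm{ab}:H(k)\to H(k)/H_{\rm sc}(k)=\pi_1(H)\otimes k^\times,$$
which is invariant under stable conjugacy. Two distinguished splittings differ by an automorphic character of $T^!(\mathbb A)$ that is trivial on coroots. Through $\mathrm{ab}$, such a character extends to every subordinate group. So a change of splitting only twists $\tau$ in Theorem 1.1.

**Lemma 2.2.1.** *There are locally constant functions $\lambda_v$ on $\pi_1(G^!)\otimes F_v^\times$ such that $\sigma_v(x)=\lambda_v(x)^{-1}\varrho(\iota x)$ is a $W$-equivariant distinguished splitting. They are trivial at complex places and on units at good places, and they satisfy the product formula.*

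*Proof.* Define a bilinear form $D$ on $Y$ by letting $D(\beta_i,\beta_j)$ be $B(\beta_i,\beta_j)$ for $i>j$, $Q(\beta_i)$ for $i=j$, and $0$ for $i<j$. By (2.1),
$$P(y(c))P(y'(c'))=(c,c')^{D(y,y')}P(y(c)y'(c')).$$

For $i,j\le r$, the coefficient of $\alpha_j$ in $\alpha_i'=s_1\cdots s_{i-1}\alpha_i$ is $\langle\alpha'_i,\beta_j\rangle$, $1$ or $0$, according as $i>j$, $i=j$ or $i<j$. Hence $D(\beta_i,\beta_j)=B(\beta_i,\check\omega_j)$, where $\check\omega_j$ is the fundamental coweight. Therefore
$$D(n_\alpha\alpha^\vee,\beta_j)=n_\alpha Q(\alpha^\vee)\langle\alpha,\check\omega_j\rangle\in n\mathbb Z.$$
For $j>r$ the left side is $0$. As $D+{}^tD=B$, the form $D$ induces a skew-symmetric $\mathbb Z/n$-valued form on $\pi_1(G^!)$.

Write $\pi_1(G^!)$ as a direct sum of cyclic groups with generators $y_i$. Let $\gamma_\psi$ be the normalized Weil index for a fixed global additive character, and put
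$$\lambda\Big(\sum y_i\otimes c_i\Big)=\prod_{i<j}(c_i,c_j)^{D(y_i,y_j)}\prod_{i:\,D(y_i,y_i)\notin n\mathbb Z}\gamma_\psi(c_i).$$
This is well defined, and has the stated local and global properties. For $x=y(c)$ and $x'=y'(c')$ in $T^!(k)$ we have
$$\lambda(xx')=(c,c')^{D(y,y')}\lambda(x)\lambda(x'),\qquad \varrho(\iota(xx'))=(c,c')^{D(y,y')}\varrho(\iota x)\varrho(\iota x').$$
So $\sigma$ is a homomorphism. Its image is central in $\tilde T(k)$ by (2.1).

Lemma 2.1.1 now shows that $\sigma$ is $W$-equivariant on regular elements, hence everywhere. For $\alpha=\alpha_i$ we have $\sigma((n_\alpha\beta_i)(c))=P_i(c^{n_\alpha})$. Conjugating back by $\dot s_1\cdots\dot s_{i-1}$ gives the first condition on a distinguished splitting. ∎

We use this $\sigma$ from now on.

### 2.3 Elementary functions and exponents

Let $k$ be good, and let $\mathcal I\subset K$ be the standard Iwahori subgroup. For strictly dominant $y\in Y^!$, let $e_y$ be the $\mathcal I$-bi-invariant function supported over $\mathcal Iy(\varpi)\mathcal I$ with
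$$e_y(\sigma(y(\varpi)))=\delta(y(\varpi))^{1/2}/\mathrm{vol}(\mathcal I).$$
Here $\delta$ is the modulus character of the Borel subgroup. The Iwahori factorization gives the following, as in the linear case [La90].

- We have $e_y*e_{y'}=e_{y+y'}$.
- For admissible $\pi$, the map $\pi^{\mathcal I}\to\pi_N^{T(\mathfrak o)}$ is onto and intertwines $e_y$ with $\sigma(y(\varpi))$. On its kernel $e_y$ is nilpotent.
- The support of $e_y$ lies over conjugates of $y(\varpi)T(\mathfrak o)$. For $x\in y(\varpi)T^!(\mathfrak o)$ we have $(e_y)_G(\sigma(x))=\mathrm{vol}(T(\mathfrak o))^{-1}$.

The *exponents* of $\pi$ are the generalized eigencharacters $\chi$ of $Y^!$ on $\pi_N^{T(\mathfrak o)}$. For irreducible spherical $\pi$ they lie in one $W$-orbit, which is $c(\pi)$. Call $\chi$ *antidominant* if $|\chi(n_\alpha\alpha^\vee)|\ge1$ for all $\alpha>0$. The same definitions apply to subordinate groups.

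For a standard Levi subgroup or a subordinate group $H$, let $W^H$ be the set of $u\in W$ carrying the dominant cone of $G$ into that of $H$. If $\chi$ is antidominant and $u\in W^H$, then $\chi\circ u^{-1}$ is antidominant for $H$. By the geometric lemma, the exponents of $\mathrm{Ind}_L^G\tau$ are the $\chi'\circ u$, with $\chi'$ an exponent of $\tau$ and $u\in W^L$.

**Lemma 2.3.1.**

1. *An irreducible spherical genuine representation has an antidominant exponent.*
2. *Let $H$ be a split linear group with adjoint torus $T_{\rm ad}$. An irreducible representation of $H(k)$ with an antidominant exponent is spherical for a $T_{\rm ad}(k)$-conjugate of $H(\mathfrak o)$.*

*Proof.* For (1), embed the representation in the principal series of an exponent $\chi$. Suppose $z=\chi(n_\alpha\alpha^\vee)$ satisfies $|z|<1$ for a simple root $\alpha$. The intertwining operator for $s_\alpha$ acts on spherical vectors by $(1-q^{-1}z)/(1-z)\ne0$ [Mc12]. So $\chi$ may be replaced by $s_\alpha\chi$. This process terminates.

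For (2), the representation embeds in $\mathrm{Ind}\,\chi$ with $\chi$ antidominant. It is therefore the Langlands subrepresentation attached to a summand of an essentially unitary unramified principal series of a Levi subgroup. These summands are permuted transitively by $T_{\rm ad}(k)$ [Ke82]. The spherical summand gives a spherical Langlands subrepresentation, by the same formula for intertwining operators. ∎

## 3. Stable conjugacy in the cover

### 3.1 Transport of lifts

Put $\Lambda=\mathbb Q/\mathbb Z(1)$. For a torus $J$ write $\hat J=X^*(J)\otimes\mathbb Q/\mathbb Z$. For a connected reductive group $I$ write $Z(\hat I)=\mathrm{Hom}(\pi_1(I),\mathbb Q/\mathbb Z)$.

A *twist* on a stack $\mathcal X$ is an étale $3$-cocycle, that is, a morphism $\mathcal X\to B^3\Lambda$. Its trivializations up to homotopy, if any exist, form a torsor under $H^2(\mathcal X,\Lambda)$. For $p$-adic $k$ we have $H^3(k,\Lambda)=0$, so a point of $\mathcal X(k)$ gives a torsor under $H^2(k,\Lambda)=\mathbb Q/\mathbb Z$. Also $H^3(F,\Lambda)=0$, so by reciprocity an $F$-point gives a canonical element of the adelic product of these torsors. At complex places everything is trivial.

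The cover comes from a pointed morphism $BG\to B^4\mu_n^{\otimes2}$, compatibly at all places and with the splitting over $G(F)$ [De96, Zh22]. The embedding of $\mu_n$ in $\mathbb C^\times$ gives $\mu_n^{\otimes2}\subset\Lambda$. Passing to loops, we obtain a twist $\mathcal L$ on the adjoint quotient stack $[G/G]$. Its torsor at $\gamma\in G(k)$ is the fiber of the cover over $\gamma$, pushed out to all roots of unity. Morphisms act by conjugation, and composition of loops gives the group law.

The geometric cohomology of $BI$ with coefficients in $\Lambda$ is $\Lambda,0,Z(\hat I),0$ in degrees $0,1,2,3$. Hence twists on $BI$ trivialized at the base point are equivalent to $Z(\hat I)$-torsors, functorially in $I$ and in the ground field. For a torus, the equivalence is cup product with the Chern class of the universal torsor.

Let $J\subset G$ be a maximal torus and $\eta\in J(k)$. Pull $\mathcal L$ back along the map $BJ\to[G/G]$ defined by $\eta$, and subtract its value at the base point. This gives a $\hat J$-torsor $\mathcal M_\eta$.

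Since $H^1(k,G)=1$, a $J$-torsor $p$ is represented by a cocycle $\varsigma\mapsto g^{-1}\varsigma(g)$, and defines the stable conjugate $\eta_p=g\eta g^{-1}$. A point $m\in\mathcal M_\eta(k)$ trivializes the twist, so it gives a bijection
$$\mathsf t_{p,m}:\{\text{lifts of }\eta\}\longrightarrow\{\text{lifts of }\eta_p\}.$$
These bijections commute with $G(k)$-conjugation and are multiplicative in $(\eta,m)$. Adding $\kappa\in\hat J^\Gamma$ to $m$ multiplies $\mathsf t_{p,m}$ by the Tate–Nakayama pairing $\langle\kappa,p\rangle$, whose sign we normalize accordingly. Transport by global data preserves rational lifts.

The centralizer $I=G_\eta$ is connected, and $\mathcal M_\eta$ is induced from the $Z(\hat I)$-torsor defined by $BI\to[G/G]$. Thus each $m$ has an image
$$\kappa_m\in\hat J/Z(\hat I).$$
Let $J_{\rm sc}$ be the preimage of $J$ in $I_{\rm sc}$. Suppose that $p$ comes from $x\in(I/J)(k)$, with invariant $\mathrm{inv}(x)\in H^1(k,J_{\rm sc})$. Then $\eta_p=\eta$, and
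$$\mathsf t_{p,m}(\tilde\eta)=\langle\kappa_m,\mathrm{inv}(x)\rangle\,\tilde\eta.\tag{3.1}$$
Indeed, $I/J$ is the fiber of $BJ\to BI$. So the twist has a tautological trivialization on $I/J$, which fixes $\tilde\eta$. This differs from $m$ by the class $\kappa_m\in H^2(I/J,\Lambda)$.

### 3.2 Computation of the torsor

Let $\mathrm{pr}:\mathcal M\to J$ be the family of the torsors $\mathcal M_\eta$.

**Proposition 3.2.1.** *There is an isomorphism $e:\mu_n\to\frac1n\mathbb Z/\mathbb Z$ with the following properties. Define $b:J[n]\to\hat J$ by $b(y(\zeta))=e(\zeta)B(y,\cdot)$.*

1. *There is a canonical multiplicative isomorphism $\mathcal M\simeq(J\times\hat J)/J[n]$, where $[tz,\kappa]=[t,\kappa+b(z)]$ and $\mathrm{pr}[t,\kappa]=t^n$.*
2. *If $m=[t,\kappa]$ and $\alpha(t^n)=1$, then $\langle\kappa_m,\alpha^\vee\rangle=\langle\kappa,\alpha^\vee\rangle+Q(\alpha^\vee)e(\alpha(t))$.*

*Proof.* The torsor $\mathcal M$ is induced from a $\hat J[n]$-torsor over $J$ trivialized at $1$. Such a torsor has no automorphisms, and is in a unique way a push-out of the Kummer torsor $t\mapsto t^n$. By uniqueness, this description respects products, conjugation and the Galois action.

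The two formulas are geometric, so we may work over $\mathbb C$ with singular cohomology. The class on $BJ$ is $Q\in\mathrm{Sym}^2X^*(J)$. Its transgression in $H^1(J)\otimes H^2(BJ)$ is $B$. This proves (1), with an $e$ independent of $(G,Q)$.

For (2) we may take $\kappa=0$. Write $t=\exp(2\pi iy/n)$, so that $\alpha(y)\in\mathbb Z$. The point $[t,0]$ is obtained from the trivialization at $1$ by transport along the path $\eta_z=\exp(2\pi izy)$, $0\le z\le1$.

Let $\mathrm{SU}(2)\subset I$ be attached to $\alpha$. The sphere $\mathrm{SU}(2)/\mathrm U(1)\subset I/J$ represents $\alpha^\vee$. Hence $\langle\kappa_m,\alpha^\vee\rangle$ is the value of the class of $\mathcal L$ in $H^3(G,\Lambda)$ on the cycle
$$[0,1]\times\mathrm{SU}(2)/\mathrm U(1)\to G,\qquad(z,g)\mapsto g\eta_zg^{-1},$$
whose two ends are points.

Deform $y$ to $\alpha(y)\alpha^\vee/2$, keeping $\alpha(y)$ fixed. The cycle becomes a map $S^3\to\mathrm{SU}(2)$ of degree $\alpha(y)$. The class restricts to $Q(\alpha^\vee)$ times the generator on $\mathrm{SU}(2)$. This gives (2) with some universal isomorphism $e'$ in place of $e$. Taking $G=\mathrm{SL}(3)$ and $t\in J[n]$, and comparing with (1), shows that $e'=e$. ∎

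This is the familiar computation of the basic gerbe along conjugacy classes [Mei03]. Note that $J/\ker b$ is the torus $J^!$ with cocharacter lattice $Y^!$. So $\mathcal M$ contains $J^!$ as a subgroup, on which $\mathrm{pr}=\iota$. For $m\in J^!(k)$, transport preserves the $n$-fold cover.

### 3.3 Linear cosets

Write $M$ for $\mathcal M$ when $J=T$. For regular $a\in\mathfrak c(k)$, let $J$ be the centralizer of $\gamma(a)$ and put $\mathcal M_a=\mathcal M_{\gamma(a)}$. The pairs $(a,m)$ with $m\in\mathcal M_a(k)$ are the $k$-points of $M^{\rm reg}/W$. Define
$$f(a,m)=\sum_{p\in H^1(k,J)}f_G\big(\mathsf t_{p,m}\tilde\gamma(a)\big).$$

The second coordinate gives a map $M\to\hat T/b(T[n])=\hat T^!$. Let $M_s$ be its fiber over $s$, a $T^!$-torsor. Put
$$\Phi_s=\{\alpha\in\Phi:\langle s,n_\alpha\alpha^\vee\rangle=0\}.$$
The Weyl group $W_s^0$ of $\Phi_s$ is normal in the stabilizer $W_s$ of $s$. Let $H=H_s$ be the subordinate group with roots $\alpha^!$, $\alpha\in\Phi_s$, and let $T_{\rm ad}$ be its adjoint torus. For $\theta\in T_{\rm ad}(F)$ we consider the coset $H\theta$ in the split reductive group $H\rtimes T_{\rm ad}$.

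**Lemma 3.3.1.** *There are $\theta\in T_{\rm ad}[n]$ and a $W_s^0$-equivariant isomorphism of $T^!$-torsors $T^!\theta\simeq M_s$ with $\mathrm{pr}(x\theta)=\iota(x)$. For $\delta\in T^!\theta$ and $\alpha\in\Phi$,*
$$\alpha\in\Phi_s\ \text{ and }\ \alpha^!(\delta)=1\iff\alpha(\mathrm{pr}\,\delta)=1\ \text{ and }\ \langle\kappa_\delta,\alpha^\vee\rangle=0.\tag{3.2}$$

*Proof.* Let $m=[t,\kappa]\in M_s$ and $\alpha\in\Phi_s$. Choose $\zeta\in\mu_n$ with $\langle\kappa,\alpha^\vee\rangle=Q(\alpha^\vee)e(\zeta)$, and put
$$\alpha^\natural(m)=(\alpha(t)\zeta)^{n/n_\alpha}.$$
This is independent of the choices, and $\alpha^\natural(xm)=\alpha^!(x)\alpha^\natural(m)$ for $x\in T^!$. Since $\langle\kappa,\alpha^\vee\rangle\alpha=b(\alpha^\vee(\zeta))$, we have
$$s_\alpha m=(n_\alpha\alpha^\vee)\big(\alpha^\natural(m)\big)^{-1}\cdot m.$$

Choose $m_s=[1,\kappa_s]\in M_s$. Define $\theta$ by $\alpha^!(\theta)=\alpha^\natural(m_s)$ for the simple roots of $\Phi_s$. Then $x\theta\mapsto xm_s$ commutes with the simple reflections. By equivariance it identifies $\alpha^!$ with $\alpha^\natural$ for all $\alpha\in\Phi_s$.

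By Proposition 3.2.1(2), the right side of (3.2) says that $\alpha(t)^{-1}$ is an admissible choice of $\zeta$. This means exactly that $\alpha\in\Phi_s$ and $\alpha^\natural(\delta)=1$. ∎

Call a semisimple $\delta\in H(k)\theta$ *$G$-regular* if its image in $\mathfrak c$ is regular. It is then strongly regular and determines a pair $(a,m)$. Its centralizer in $H$ is $J^!$. The $G$-regular stable classes are exactly the $k$-points of $M_s^{\rm reg}/W_s^0$, by [Ko82] applied to $H\rtimes T_{\rm ad}$. The same holds over $F$.

## 4. Local comparison

### 4.1 Statement

Fix $s$, $H$ and $\theta$ as above. Put $\lambda(h\theta)=\lambda(\mathrm{ab}(h))$, a stable class function on $H(k)\theta$. We say that $f'\in C_c^\infty(H(k)\theta)$ *matches* $f$ if
$$f'^{\,\rm st}(\delta)=\lambda(\delta)f(a,m)\qquad\text{for all $G$-regular }\delta.$$

We recall Arthur's multipliers [Ar83]. Let $\mathfrak h$ be the real span of the cocharacters in a complexified Cartan subalgebra of $G(F_\infty)$, and let $W_\infty$ be its Weyl group. Let $\mathcal E$ be the algebra of $W_\infty$-invariant distributions of compact support on $\mathfrak h$. For $\omega\in\mathcal E$ and a test function $f$, there is a test function $f_\omega$ with
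$$\pi(f_\omega)=\hat\omega(\nu_\pi)\pi(f),$$
where $\nu_\pi$ is the infinitesimal character. The radius of the support of $f_\omega$ is at most the sum of the radii for $f$ and $\omega$. Through $d\iota$, the algebra $\mathcal E$ also acts on test functions on $H(F_\infty)\theta$.

**Proposition 4.1.1.**

1. *Every test function $f$ on $G(F_\infty)$ has a match $f'$, and $f'_\omega$ matches $f_\omega$.*
2. *At a good place, $\sum_{u\in W^H}e_{uy}\theta$ matches $e_y$. For any pair $(a,m)$, we have $e_y(a,m)=0$ unless $J$ is split.*
3. *At any finite place, the idempotent $e_U$ of a sufficiently small principal congruence subgroup has a match.*
4. *At a good place, $1_{H(\mathfrak o)\theta}$ matches the unit $e_K$. For any pair $(a,m)$ lying over $s$, we have $e_K(a,m)=0$ unless inertia acts on $X^*(J)$ through $W_s^0$.*

If $J$ is split, Lemmas 2.1.1 and 2.2.1 give $\lambda(\delta)f(a,m)=f_G(\sigma(x))$ for $\delta=x\theta$. Together with §2.3, this proves (2).

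For a complex group, the functions $f_G$ are exactly the Weyl-invariant elements of $C_c^\infty(T(\mathbb C))$ that are finite under the compact torus [CD90]. Pull-back by $\iota$ preserves these conditions, and $H(\mathbb C)\theta$ is a central translate of $H(\mathbb C)$. A multiplier multiplies the Fourier transform on the torus by $\hat\omega$. This proves (1).

### 4.2 Inputs from Lie algebras

Let $I$ be quasi-split over a $p$-adic field $k$. Consider an endoscopic datum of $I_{\rm sc}$ with semisimple element $\kappa$. Let $\mathfrak e$ be the Lie algebra of its endoscopic group, together with the center of $\mathfrak i$. A regular $X_0\in\mathfrak i(k)$ coming from a class in $\mathfrak e$, with centralizer $J$, defines
$$\varphi^\kappa(X_0)=|D^{\mathfrak i}(X_0)|^{1/2}\int_{(I/J)(k)}\langle\kappa,\mathrm{inv}(x)\rangle^{-1}\varphi(\mathrm{Ad}(x)X_0)\,dx.$$
We use the following results.

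**(L1)** If $X_0$ is taken in a Kostant section and $\varphi\in C_c^\infty(\mathfrak i(k))$, then $\varphi^\kappa$ is a stable orbital integral on $\mathfrak e(k)$. This is Waldspurger's transfer theorem [Wa97, Ng10], with Kottwitz's formula for the transfer factor [Ko99].

**(L2)** Suppose that $I$ is reductive over $\mathfrak o$, that $p$ is large, and that $X_0\in\mathfrak i(\mathfrak o)$ has regular reduction. If the datum is unramified, then $1_{\mathfrak i(\mathfrak o)}^\kappa=1_{\mathfrak e(\mathfrak o)}^{\rm st}$ [Ng10, Théorème 1.11.1], [CHL11]. If it is ramified, then $1_{\mathfrak i(\mathfrak o)}^\kappa=0$. Indeed, $I_{\rm ad}(\mathfrak o)$ then multiplies the integrand by a non-trivial character, as in [Ko86, Proposition 7.5].

**(L3)** Consider two quasi-split groups and a Galois-equivariant isomorphism of their rational cocharacter spaces, which identifies the Weyl groups and sends coroots to positive multiples of coroots. Then their Lie algebras have the same spaces of stable orbital integrals. If they are unramified and $p$ is large, the characteristic functions of hyperspecial lattices have equal stable orbital integrals. These are the non-standard transfer and fundamental lemma [Wa08, §1.8], [Ng10, Théorème 1.12.7], [CHL11].

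### 4.3 Descent

We prove (3) and (4) together. For small $X$, let $\widetilde{\exp}X$ be the $n$-th power of any lift of $\exp(X/n)$. This map commutes with conjugation and is additive on commuting small elements. It gives the splitting over $U$. At a good place it is defined for all topologically nilpotent $X$, and agrees with the splitting over $K$.

In case (3), put $\eta=1$ and $I=G$. Over the class of $1$, the section $\gamma$ takes a value $\exp N_0$ with $N_0$ regular nilpotent. Let $a$ lie in a small compact open neighborhood $\mathcal V$ of that class. Then
$$\tilde\gamma(a)=\tilde\eta\,\widetilde{\exp}X_0,\tag{4.1}$$
where $\tilde\eta\in\mu_n$ is constant and $X_0$ is close to $N_0$. So $X_0$ is $I_{\rm sc}(k)$-conjugate to a point of the Kostant section through $N_0$. We take $U=\exp\mathfrak u$ lying over $\mathcal V$, and put $\varphi=\mathrm{vol}(U)^{-1}1_{\mathfrak u}$.

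In case (4), both sides vanish unless $a\in\mathfrak c(\mathfrak o)$. Then $\tilde\gamma(a)\in K$, and we let (4.1) be its topological Jordan decomposition in $K$. The group $I=G_\eta$ is reductive over $\mathfrak o$. The element $X_0\in\mathfrak i(\mathfrak o)$ has regular reduction, because $\gamma(a)$ does. We put $\varphi=1_{\mathfrak i(\mathfrak o)}$.

In both cases write $m=m_0m_1$, with $m_1=[\exp(X_0/n),0]$ and $m_0\in\mathcal M_\eta(k)$. Put $\kappa=\kappa_{m_0}$.

Transport by $m_1$ preserves the lifts $\widetilde{\exp}$. To see this, let $X_0$ vary in a lattice of $\mathrm{Lie}\,J(k)$. By multiplicativity, the discrepancy is a homomorphism to $\mu_n$, so it vanishes on $n$ times the lattice. This suffices after shrinking $\mathcal V$ in case (3), and because $p\nmid n$ in case (4). With (3.1), we find that for $x\in(I/J)(k)$ the transport of $\tilde\gamma(a)$ is
$$\langle\kappa,\mathrm{inv}(x)\rangle\,\tilde\eta\,\widetilde{\exp}(\mathrm{Ad}(x)X_0).$$

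In case (3) this gives $e_U(a,m)=\tilde\eta^{-1}\varphi^\kappa(X_0)$. In case (4), the elements of $K$ in the stable class are the $K$-conjugates of the $\eta\exp X$, with $X\in\mathfrak i(\mathfrak o)$ stably conjugate to $X_0$ [Ko86, Proposition 7.1]. Hence $e_K(a,m)=\varphi^\kappa(X_0)$.

By (3.2), the roots of the endoscopic group defined by $\kappa$ lie in $\Phi_s$. So (L2) gives the vanishing assertion in (4).

Now suppose that $(a,m)$ comes from $\delta\in H(k)\theta$. The factorization of $m$ becomes
$$\delta=\delta_0\exp Z,\qquad Z=d\iota^{-1}X_0.$$
After stable conjugation, the connected centralizer $H_0$ of $\delta_0$ in $H$ is quasi-split. By Proposition 3.2.1(2), $\kappa$ depends only on $\delta_0$, not on $Z$. By (3.2), the roots of $H_0$ are the $\alpha^!$ for which $\alpha$ is a root of $\mathfrak e$. The Galois actions agree, since both come from $J$. Thus (L3) applies to $\mathfrak e$ and $\mathrm{Lie}\,H_0$.

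In case (3), (L1) and (L3) show that $Z\mapsto\lambda(\delta)e_U(a,m)$ is a stable orbital integral on an invariant neighborhood of $0$ in $\mathrm{Lie}\,H_0(k)$. There are finitely many stable classes $\delta_0$, and these neighborhoods cover the support. Harish-Chandra descent for stable orbital integrals [LS90, Lemma 2.2.A], [MW16, I.4.8] now produces a match.

In case (4), suppose first that $H_0$ is ramified. Then the stable class of $\delta$ does not meet $H(\mathfrak o)\theta$, and both sides vanish by (L2).

If $H_0$ is unramified, then $\delta_0$ lies in an unramified maximal torus of $H\rtimes T_{\rm ad}$. By Lang's theorem we may assume $\delta_0\in H(\mathfrak o)\theta$. Then $\lambda(\delta)=1$, and the usual descent gives
$$1_{H(\mathfrak o)\theta}^{\rm st}(\delta)=1_{\mathrm{Lie}\,H_0(\mathfrak o)}^{\rm st}(Z)$$
[Ko86, Proposition 7.1], [Wa08, §5]. This equals $\varphi^\kappa(X_0)$ by (L3) and (L2). No volume factor arises from central isogenies, since isogenous groups over a finite field have the same number of points. ∎

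## 5. The regular elliptic terms

### 5.1 Families of test functions

Let $S$ be a finite set of places containing the Archimedean places and all places that are not good. Let $\Sigma$ be a non-empty finite set of places outside $S$. We call $\Sigma$ *large* if no non-trivial extension of $F$ of degree at most $|W|$, unramified outside $S$, splits completely at all places of $\Sigma$. Large sets exist by the theorems of Hermite and Chebotarev.

Let $\mathcal Y$ be the semigroup of families $y=(y_v)_{v\in\Sigma}$ of strictly dominant elements of $Y^!$. Put
$$\mathcal A=\mathcal E\otimes\mathbb C[\mathcal Y].$$

A *family* consists of a space $\mathbf G$, a test function $f_S$ at the places of $S$, and elements $u_v\in W$ for $v\in\Sigma$. Either $\mathbf G=\tilde G$ and $u_v=1$, or $\mathbf G=H\theta$ with $H$ subordinate, $\theta\in T_{\rm ad}[n]$ and $u_v\in W^H$. In the second case the family is called *linear*. For $\Theta=\omega\otimes y\in\mathcal A$ put
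$$f^\Theta=(f_S)_\omega\otimes\bigotimes_{v\in\Sigma}e_{u_vy_v}\otimes\bigotimes_{v\notin S\cup\Sigma}e_{K_v},$$
where the factors outside $S$ are translated by $\theta$ in the linear case. Extend this linearly in $\Theta$.

Let $A\simeq\mathbb R_{>0}^{\dim Z}$ be the usual central Archimedean subgroup of the underlying group. Test functions are tacitly integrated over $A$. Let $E(f)$ be the sum of the adelic orbital integrals of $f$ over the strongly regular elliptic rational classes, each weighted by the covolume of its centralizer modulo $A$. For a coset, let $SE(f)$ be the sum of the adelic stable orbital integrals over the strongly regular elliptic stable classes.

**Proposition 5.1.1.** *Let $\Sigma$ be large. Consider the family on $\tilde G$ with $f_S=f_\infty\otimes e_U$, where $U$ is as in Proposition 4.1.1(3) at each finite place of $S$. There are finitely many linear families $f_i$ and constants $c_i$ such that*
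$$E(f^\Theta)=\sum_ic_iE(f_i^\Theta)\qquad\text{for all }\Theta\in\mathcal A.$$
*The components of the $f_i$ at the finite places of $S$ lie in a finite set independent of $\Sigma$ and $f_\infty$.*

The groups $H$ occurring here have the same $A$ as $G$, via $\iota$. Translation by $A$ respects matching, so we ignore the integration over $A$ in the proof.

### 5.2 One stable class

**Lemma 5.2.1.** *Let $a\in\mathfrak c(F)$ be regular elliptic, with centralizer $J$ and Tamagawa number $\mathrm{Tam}(J)$. For $f=\prod f_v$,*
$$\mathrm{Tam}(J)\sum_{p\in H^1(F,J)}f_G(\gamma(a)_p)=\sum_{m\in\mathcal M_a(F)/Z(\hat G)}\ \prod_vf_v(a,m).$$

*Proof.* As $H^1(F,G)=1$, the left side runs over the rational classes in the stable class.

Suppose $\mathcal M_a(F)$ contains a point $m$. Then the rational lift of $\gamma(a)_p$ is $(\mathsf t_{p,m}\tilde\gamma(a))_v$. The assertion is Fourier inversion for the exact sequence
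$$H^1(F,J)\to\bigoplus_vH^1(F_v,J)\to\big(\hat J^\Gamma/Z(\hat G)\big)^\vee,$$
together with Ono's formula for $\mathrm{Tam}(J)$.

It remains to show that $\mathcal M_a(F)\ne\emptyset$ when the left side is non-zero. Embed $J$ in an induced torus $R$, with quotient $C$. Since $F$ has strict cohomological dimension $2$, we have $H^2(F,\hat C)=0$. So $\mathcal M_a$ is induced from an $\hat R$-torsor. This torsor defines a character $\chi$ of finite order of $R(\mathbb A)/R(F)$.

For $z\in C(F_v)$, the fiber of $R\to C$ over $z$ is a $J$-torsor $p_z$, whose push-out to $R$ is trivialized. By §3.1 our twist is pulled back from $BR$. So this trivialization transports $\tilde\gamma(a)$ to a lift of $\gamma(a)_{p_z}$. Let $O_v(z)$ be the orbital integral of $f_v$ at that lift. The sum on the left is
$$\sum_{z\in C(F)/R(F)}\prod_vO_v(z).$$

An element $x\in R(F_v)$ with image $\bar x$ gives an isomorphism $p_z\simeq p_{z\bar x}$, which changes the trivialization by $x$. Hence $O_v(z\bar x)=\chi_v(x)^{\pm1}O_v(z)$, with a universal sign. If $x\in R(\mathbb A)$ and $\bar x\in C(F)$, translation by $\bar x$ permutes the terms of the sum and multiplies it by $\chi(x)^{\pm1}$. Thus $\chi(x)=1$.

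So $\chi$ factors through an open subgroup of finite index in $C(\mathbb A)/C(F)$. It extends to a character of finite order of this group, which comes from $H^1(F,\hat C)$ by global duality. The class of $\chi$ therefore maps to $0$ in $H^1(F,\hat J)$, and $\mathcal M_a$ is trivial. ∎

### 5.3 Proof of Proposition 5.1.1

Let $J$ be elliptic. Then $|W|$ kills $(\hat J^!)^\Gamma$ modulo the divisible image of $Z(\hat G)$. So each class in $\mathcal M_a(F)/Z(\hat G)$ has representatives lying over the $|W|$-torsion of $\hat T^!$. Their number is independent of $a$ and of the class. By Lemma 5.2.1, $E(f^\Theta)$ is a constant multiple of $\sum\prod_vf_v^\Theta(a,m)$, taken over the elliptic $F$-points of $M^{\rm reg}/W$ above this finite set of $s$.

Such a point determines a homomorphism $\Gamma\to W_s/W_s^0$. If its term is non-zero, this homomorphism is unramified outside $S$ and trivial at the places of $\Sigma$, by Proposition 4.1.1(2) and (4). Since $\Sigma$ is large, it is trivial. So $(a,m)$ comes from exactly $|W_s/W_s^0|$ stable classes in $H_s(F)\theta$.

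Now apply Proposition 4.1.1 and the product formula for $\lambda$. We find that $E(f^\Theta)$ is a fixed linear combination of terms $SE(f'^{\,\Theta})$, for linear families $f'$. The supports at $\Sigma$ contain only $G$-regular elements, so no class has been added.

It remains to pass from $SE$ to $E$ on a coset $H\theta$. By the usual stabilization of regular elliptic terms [Ko86, KS99], $E(f'^{\,\Theta})$ is a non-zero constant times the sum of $SE(f'^{\,\Theta})$ and the $\kappa$-orbital integrals with $\kappa\ne0$. By [Ko86, Proposition 7.5] and the argument just given, only split endoscopic groups $H'$ contribute. These are subordinate groups of smaller dimension.

For such $H'$, the ordinary transfer and fundamental lemma for $H\rtimes T_{\rm ad}$ [LS87, Wa97, Ng10] restrict to the cosets $H\theta$ and $H'\theta$. We use the obvious embedding of $L$-groups. The transfer factor without its discriminant term is then constant on the split torus. So multipliers and elementary functions transfer as in Proposition 4.1.1(1) and (2).

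The terms with $\kappa\ne0$ are thus a combination of terms $SE(f''^{\,\Theta})$, for linear families on the cosets $H'\theta$. Induction on $\dim H$ finishes the proof. At the finite places of $S$ we have made finitely many transfers, none of which involves $\Sigma$ or $f_\infty$. ∎

## 6. From elliptic terms to eigenvalues

### 6.1 The comparison theorem

A *system* is a pair $\xi=(\nu,(\chi_v)_{v\in\Sigma})$, where $\nu\in\mathfrak h_{\mathbb C}^*$ and each $\chi_v$ is a character of $Y^!$. It defines a character of $\mathcal A$ by
$$(\omega\otimes y)(\xi)=\hat\omega(\nu)\prod_v\chi_v(y_v).$$

For each family, fix principal congruence subgroups at the finite places of $S$ under which $f_S$ is left invariant. Let $\mathcal U$ be their product with the $\mathcal I_v$ for $v\in\Sigma$, and with the $K_v$ elsewhere.

We say that $\xi$ *occurs* in the family if there are a standard Levi subgroup $L$ of the underlying group and a cuspidal representation $\tau$ of $L$, genuine in the case of the cover, such that:

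- $\mathrm{Ind}\,\tau$ has non-zero $\mathcal U$-fixed vectors;
- its infinitesimal character lies in $W_\infty\nu$;
- it has the exponent $\chi_v\circ u_v^{-1}$ at each $v\in\Sigma$.

If $L$ can be taken proper, we call $\xi$ *Eisenstein* for the family.

For a family on $\tilde G$, put
$$m(\xi)=\sum_\pi\mathrm{tr}\,\pi_S(f_S)\prod_{v\in\Sigma}(\text{multiplicity of the exponent }\chi_v\text{ in }\pi_v).$$
Here $\pi$ runs, with multiplicities, over the genuine cuspidal representations that are trivial on $A$, unramified outside $S\cup\Sigma$, and of infinitesimal character $\nu$. Only finitely many terms are non-zero.

**Theorem 6.1.1.** *Let $f$ be a family on $\tilde G$, and let $f_i$ be finitely many linear families with $E(f^\Theta)=\sum c_iE(f_i^\Theta)$ for all $\Theta\in\mathcal A$. If $\xi$ is not Eisenstein for $f$ and $m(\xi)\ne0$, then $\xi$ occurs in some $f_i$.*

### 6.2 Support of the kernel

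Fix $v_0\in\Sigma$. Choose a strictly dominant $y_0\in Y^!$ such that $\langle\rho_P,uy_0\rangle\ne0$ for all $u\in W$ and all standard maximal parabolic subgroups $P$ of the groups involved. This excludes only finitely many hyperplanes. Placing $y_0$ at $v_0$, put
$$\Theta_j=\Theta\cdot(\omega\otimes y_0)^j\qquad(\Theta\in\mathcal A,\ \omega\in\mathcal E).$$

For any one of our families, let
$$K_j(x)=\sum_{\gamma\in\mathbf G(F)}f^{\Theta_j}(x^{-1}\gamma x).$$
We take $x$ in a fixed Siegel set modulo $A$, and write $\|x\|$ for the height of its image in the adjoint group.

**Lemma 6.2.1.** *There are $r_0,C_1>0$, independent of $\Theta$ and $\omega$, with the following property. If $\omega$ is supported in the ball of radius $r_0$, then for all large $j$,*
$$E(f^{\Theta_j})=\int_{\Omega_j}K_j(x)\,dx,$$
*where $\Omega_j$ is the image of $\{\|x\|\le e^{C_1j}\}$ in the automorphic quotient.*

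*Proof.* Let $\gamma$ contribute to $K_j(x)$. At $v_0$ it is conjugate to a unit multiple of $(u(jy_0+y))(\varpi)$, with $y$ in a finite set. So it is strongly regular.

Suppose that $\gamma$ normalizes a maximal parabolic subgroup $P$ defined over $F$. Put $z=\det(\mathrm{Ad}\,\gamma\mid\mathfrak n_P)\in F^\times$. By the choice of $y_0$, we have
$$\big|\log|z|_{v_0}\big|\ge cj-O(1)$$
for some $c>0$. The other finite places contribute $O(1)$ to $\sum_v\log|z|_v$. The Archimedean places contribute at most $Cr_0j+O(1)$, where $C$ depends only on the group. If $r_0<c/C$, this contradicts the product formula for large $j$. So $\gamma$ is elliptic.

Next we bound $x$. Let $\alpha$ be a simple root, and let $P$ be the corresponding maximal parabolic subgroup. Take a representation of the adjoint group with a rational highest weight vector $\mathsf v$, of weight $\mu$, whose line has stabilizer $P$. Since $\gamma$ does not normalize $P$, the vector $\gamma\mathsf v$ has a non-zero component of weight at most $\mu-\alpha$.

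Let $t$ be the torus component of $x$. The product formula gives the following inequalities of adelic heights:
$$|\alpha(t)|\,|\mu(t)|^{-1}\ll\|x^{-1}\gamma\mathsf v\|\le\|x^{-1}\gamma x\|_{\rm op}\,\|x^{-1}\mathsf v\|\ll e^{C'j}|\mu(t)|^{-1}.$$
Here $C'$ depends only on $y_0$ and $r_0$. Thus $|\alpha(t)|\ll e^{C'j}$ for all simple $\alpha$. So $K_j$ is supported in $\Omega_j$ for a suitable $C_1$, and its integral unfolds to $E(f^{\Theta_j})$. ∎

### 6.3 Removing one cuspidal datum

Let $(L,\tau)$ be a cuspidal datum for the group underlying one of our families, with $\tau$ trivial on $A_L$. Write $\tau_\mu$ for its twists, where $\mu$ runs through the complex dual $\mathfrak a^*$ of $\mathrm{Lie}(A_L/A)$. The algebra $\mathcal A$ acts on $(\mathrm{Ind}\,\tau_\mu)^{\mathcal U}$.

**Lemma 6.3.1.** *Suppose $\xi$ is not a generalized eigencharacter of $\mathcal A$ on any $(\mathrm{Ind}\,\tau_\mu)^{\mathcal U}$. Then some $\Theta\in\mathcal A$ with $\Theta(\xi)\ne0$ annihilates all these spaces.*

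*Proof.* By the geometric lemma, the non-zero generalized eigencharacters of $\mathcal Y$ form finitely many families $\mu\mapsto\chi^{(i)}_\mu$. Each value $\chi^{(i)}_\mu(y)$ is a constant times $e^{\langle\mu,Z\rangle}$, with $Z$ real. The infinitesimal character is $\nu_\tau+\mu$.

Fix $i$. There are finitely many $\mu$ with $\nu_\tau+\mu\in W_\infty\nu$, and for each of them $\chi^{(i)}_\mu\ne\chi$. Choose $h\in\mathbb C[\mathcal Y]$ with $\chi^{(i)}_\mu(h)\ne\chi(h)$ for all these $\mu$.

Extend the function $\nu_\tau+\mu\mapsto\chi^{(i)}_\mu(h)$ to $\mathfrak h^*_{\mathbb C}$ by projection, and add a generic affine function vanishing on $\nu_\tau+\mathfrak a^*$. The result $g$ is the Fourier transform of a distribution of finite support. It satisfies $g(w\nu)\ne\chi(h)$ for all $w\in W_\infty$.

For any $y\in\mathcal Y$, the element
$$\Theta^{(i)}=y\prod_{w\in W_\infty}(h-g\circ w)$$
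belongs to $\mathcal A$. It vanishes on the $i$-th family and not at $\xi$. The spaces of Iwahori-fixed vectors at $\Sigma$ have dimension independent of $\mu$. So a sufficiently high power of $\prod_i\Theta^{(i)}$ has the required property. ∎

### 6.4 Proof of Theorem 6.1.1

Suppose that $\xi$ occurs in no $f_i$. Choose a smooth $\omega\in\mathcal E$, supported in the ball of radius $r_0$, with $\hat\omega(\nu)=1$. Let $\epsilon>0$, to be fixed at the end.

Consider one of the families. Its test functions act on the automorphic $L^2$-space modulo $A$, on which $\theta$ acts unitarily in the case of a coset. Denote this action by $R$. The images of these operators consist of $\mathcal U$-fixed vectors whose $K_\infty$-types lie in a fixed finite set. Let $\mathcal H$ be the closed subrepresentation generated by all such vectors.

**The far spectrum.** We use the decomposition of $\mathcal H$ by cuspidal data, which is valid for covers [MW94]. The spectrum of the component of $(L,\tau)$ consists of unitary subquotients of the $\mathrm{Ind}\,\tau_\mu$. Their infinitesimal characters have norm at least $\|\nu_\tau\|$. They have uniformly bounded real part, because the $K_\infty$-types are fixed.

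Since $\omega$ is smooth, there is a $d$ such that $|\hat\omega|\le\epsilon$ on all components with $\|\nu_\tau\|>d$. Let $\Pi$ be the orthogonal projection onto their sum. The operator $\Delta$ defined by $\omega\otimes y_0$ then satisfies
$$\|\Pi\Delta^j\|\le(\epsilon C_2)^j,\tag{6.1}$$
where $C_2$ is the $L^1$-norm of the elementary function attached to $y_0$.

**The near spectrum.** Only finitely many components of $\mathcal H$ have $\|\nu_\tau\|\le d$, by the discreteness of the cuspidal spectrum. Lemma 6.3.1 applies to all of them, except the cuspidal representations of $\tilde G$ itself in which $\xi$ appears. In those, we can annihilate the finitely many generalized eigenspaces other than that of $\xi$.

Let $\Theta$ be the product of the resulting elements of $\mathcal A$, over all families. Then $\Theta(\xi)\ne0$. The operator $(1-\Pi)R(f^{\Theta_j})$ is zero for the linear families. For the family on $\tilde G$, it has finite rank and trace
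$$\Theta(\xi)\,m(\xi)\,\chi_{v_0}(y_0)^j.$$
Its kernel is a combination of a fixed finite set of products of cusp forms, with coefficients of at most exponential growth in $j$. Cusp forms decrease rapidly. So the integral of this kernel over the diagonal outside $\Omega_j$ is $O(\epsilon^j)$.

**The estimate.** By the Dixmier–Malliavin theorem, $f^\Theta$ is a finite sum of products $h*h'$ of smooth functions of compact support. We may take the finite component of $h$ to be the idempotent of $\mathcal U$. Then $R(h)$ commutes with $\Pi$ and $\Delta$, so
$$\Pi R(f^{\Theta_j})=\sum R(h)\,\Pi\Delta^j\,R(h').$$

The kernels of $R(h)$ and $R(h')$ have $L^2$-norm $O(\|x\|^{N})$ in one variable when the other variable is $x$. The exponent $N$ depends only on the group [MW94, §I.2]. By Cauchy–Schwarz and (6.1), the kernel of $\Pi R(f^{\Theta_j})$ at $(x,x)$ is
$$O\big((\epsilon C_2)^j\|x\|^{2N}\big).$$
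Its integral over $\Omega_j$ is therefore $O((\epsilon C_3)^j)$, for a constant $C_3\ge1$ common to all families. The implied constant depends on $\Theta$, but $C_3$ is independent of $\Theta$ and of $\epsilon$.

Lemma 6.2.1 now gives
$$E(f^{\Theta_j})=\Theta(\xi)m(\xi)\chi_{v_0}(y_0)^j+O((\epsilon C_3)^j),\qquad E(f_i^{\Theta_j})=O((\epsilon C_3)^j).$$
Choose $\epsilon$ with $\epsilon C_3<|\chi_{v_0}(y_0)|$. The assumed identity then fails for large $j$, a contradiction. ∎

## 7. Proof of the main theorems

### 7.1 Existence of the lift

**Theorem 7.1.1.** *Let $\pi$ be a genuine automorphic representation of $\tilde G$, with infinitesimal character $\nu$. There are a subordinate group $H$ and a cuspidal representation $\tau$ of $H(\mathbb A)$, with infinitesimal character in $W_\infty\nu$, such that $c(\tau_v)$ maps to $c(\pi_v)$ for almost all $v$.*

*Proof.* The preceding sections apply to every standard Levi subgroup of $G$. Choose $S$ so that the places outside $S$ are good for all these groups, $\pi$ is unramified outside $S$, and the ring of $S$-integers is principal. Choose a principal congruence level at the finite places of $S$ at which $\pi$ has fixed vectors. We take it deep enough for Proposition 4.1.1(3) to hold for all standard Levi subgroups.

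Let $\Sigma$ be large. Consider the pairs $(L,\pi')$, with $L$ a standard Levi subgroup and $\pi'$ a genuine cuspidal representation of $\tilde L$, such that:

- $\pi'$ has the chosen level at $S$, and is unramified outside $S\cup\Sigma$;
- its infinitesimal character lies in $W_\infty\nu$;
- for each $v\in\Sigma$, it has an $L$-antidominant exponent $\chi_v$ in the $W$-orbit $c(\pi_v)$.

The cuspidal support of $\pi$ gives such a pair, by Lemma 2.3.1(1). Choose a pair with $L$ minimal.

Twist $\pi'$ to be trivial on $A_L$, and pass to the splitting of Lemma 2.2.1 for $L$. Together, these changes multiply the eigenvalues by an automorphic character of $T^!(\mathbb A)$ that is trivial on the coroots of $L^!$. This character is unramified outside $S$, and its conductor is bounded independently of $\Sigma$. By §2.2 it can be undone on any group subordinate to $\tilde L$, so we suppress it.

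Let $\xi$ be the system formed by the infinitesimal character of $\pi'$ and the $\chi_v$. Take the family on $\tilde L$ with $f_S=(h*h^*)\otimes e_U$, where $\pi'_\infty(h)\ne0$. All terms of $m(\xi)$ are non-negative, and the term of $\pi'$ is positive. By the minimality of $L$ and the geometric lemma (§2.3), $\xi$ is not Eisenstein.

By Proposition 5.1.1 and Theorem 6.1.1, $\xi$ occurs in a linear family. Apply the geometric lemma once more. We obtain a group $H_\Sigma$ subordinate to $\tilde G$ and a cuspidal representation $\tau_\Sigma$ of $H_\Sigma(\mathbb A)$, such that:

- its level at $S$ is bounded independently of $\Sigma$, and it is unramified outside $S\cup\Sigma$;
- its infinitesimal character lies in $W_\infty\nu$;
- for each $v\in\Sigma$, it has an antidominant exponent in $c(\pi_v)$.

By Lemma 2.3.1(2), at each $v\in\Sigma$ the representation $\tau_\Sigma$ is spherical for a $T_{\rm ad}(F_v)$-conjugate of $H_\Sigma(\mathfrak o_v)$. Since the $S$-integers are principal, conjugation by one element of $T_{\rm ad}(F)$ makes it unramified at all places outside $S$. This conjugation preserves exponents and the infinitesimal character. The level at $S$ remains bounded, because the image of $T^!(F_S)$ has finite index in $T_{\rm ad}(F_S)$.

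There are finitely many subordinate groups. By Harish-Chandra's finiteness theorem, each has finitely many cuspidal representations of given level and infinitesimal character. So one pair $(H,\tau)$ is obtained for a cofinal collection of sets $\Sigma$. For this pair, $c(\tau_v)$ maps to $c(\pi_v)$ at every $v\notin S$. ∎

### 7.2 Classical dual groups

**Corollary 7.2.1.** *Suppose that $\tilde G^\vee$ is $\mathrm{GL}(N,\mathbb C)$, $\mathrm{Sp}(N,\mathbb C)$ or $\mathrm{SO}(N,\mathbb C)$. For every genuine automorphic representation $\pi$, there is a unique isobaric automorphic representation of $\mathrm{GL}(N,\mathbb A)$ whose Satake parameter is the image of $c(\pi_v)$ for almost all $v$.*

*Proof.* A connected reductive subgroup of maximal rank in $\tilde G^\vee$ is a product of general linear, symplectic and special orthogonal groups, embedded in the standard way. So the group $H$ of Theorem 7.1.1 is a product of general linear groups and split classical groups. By Cai–Friedberg–Kaplan [CFK24], every cuspidal representation of a split symplectic or special orthogonal group has a weak lift to the general linear group. Take the isobaric sum prescribed by the restriction of the standard representation to $H^\vee$. Uniqueness is strong multiplicity one. ∎

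For $G=\mathrm{Sp}(2r)$ and $Q=\sum x_i^2$, we have $Y^!=n'\mathbb Z^r$ with $n'=n/\gcd(n,2)$. The coroots of $G^!$ are $\pm ne_i$ and $n'(\pm e_i\pm e_j)$. Hence $\tilde G^\vee$ is $\mathrm{SO}(2r+1,\mathbb C)$ for odd $n$ and $\mathrm{Sp}(2r,\mathbb C)$ for even $n$. This proves Theorem 1.2.

In particular, let $\pi$ be a genuine automorphic representation of any of these covers, and let $\pi_1$ be a cuspidal representation of a general linear group. Then $L^S(z,\pi\times\pi_1)$ is a product of Rankin–Selberg $L$-functions. It continues meromorphically with finitely many poles, and has a functional equation.
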